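\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\usepackage[T1]{fontenc}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\chibar}{\overline{\chi}}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{On the equation $x^r+y^r=z^p$ with $r$ dividing $z$}
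\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Generalized Fermat equations, Frey abelian varieties, Eisenstein congruences}
\subjclass[2020]{Primary 11D41}

\begin{abstract}
We show that for a set of primes $r$ of positive lower density, containing every regular prime $r\ge5$, the equation $x^r+y^r=z^p$ has no non-trivial primitive solution with $r\mid z$ once the prime $p$ is large. The proof uses a Frey elliptic curve, a Frey abelian variety of dimension $(r-1)/2$, and two criteria which eliminate Hilbert newforms without computing them. It also solves $x^r+y^r=Cz^p$, for large $p$, for explicit infinite families of pairs $(r,C)$.
\end{abstract}

\maketitle

\section{Introduction}

Among the families of generalized Fermat equations singled out in Darmon's program \cite{darmon} is
\begin{equation}\label{rrp}
x^r+y^r=z^p,
\end{equation}
where $r\ge5$ is a fixed prime and the prime $p$ varies. A solution $(x,y,z)\in\Z^3$ is \emph{primitive} if $\gcd(x,y)=1$ and \emph{non-trivial} if $xyz\ne0$. Conjecturally no solution is both. The modular method attaches to such a solution a Frey variety over $K=\Q(\zeta_r)^+$, and then a Hilbert newform belonging to a finite list independent of $p$. Every form in the list has to be eliminated. When $r\nmid z$, the list contains the form coming from the solution $(1,0,1)$, and no way of eliminating it is known. When $r\mid z$ this form is absent, and the difficulty is that the list grows very quickly with $r$.

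The case $r\mid z$ has so far been settled for finitely many $r$. Billerey, Chen, Dieulefait and Freitas treated $r=5$ in \cite{multifrey} and $r=11$ in \cite{programI}. Their recent method of Legendre descent \cite{legendre} excludes, for large $p$, the solutions with $r\mid z$ and $z$ odd for the $250$ primes $5\le r<3000$ such that $2$ is inert in $K$. For $143$ of these primes they also remove the parity condition. Their proof requires a computation of classical newforms for each $r$.

Our aim is to deal with infinitely many $r$ at once. We consider the following two conditions.
\begin{enumerate}
\item[(R)] The prime $r$ is regular, that is, prime to the class number of $\Q(\zeta_r)$.
\item[(Q)] We have $r\equiv1\pmod 4$, the order of $2$ modulo $r$ is even, and $r$ is a quadratic non-residue modulo at least one of $3,5,7,13$.
\end{enumerate}

\begin{theorem}\label{main}
Let $r\ge5$ be a prime satisfying \textup{(R)} or \textup{(Q)}. There is a constant $B(r)$ such that, for all primes $p>B(r)$, equation \eqref{rrp} has no non-trivial primitive solution with $r\mid z$.
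\end{theorem}

The first two requirements in (Q) hold whenever $r\equiv5\pmod 8$. By Dirichlet's theorem, (Q) therefore holds for a set of primes of lower density at least $15/64$. Condition (R) is expected to hold for about $61\%$ of all primes. Theorem~\ref{main} does not cover every $r$: the primes $5\le r<200$ left out are $59$, $67$, $103$ and $131$. For these we refer to \cite{legendre}.

Our arguments apply more generally to
\begin{equation}\label{rrpC}
x^r+y^r=Cz^p.
\end{equation}
For general $r$, Freitas and Najman \cite{FN} studied the solutions with $2\mid x+y$ or $r\mid x+y$ for a positive proportion of exponents $p$. Freitas \cite{freitas26} then solved \eqref{rrpC} for $r\ge11$, all large $p$, and infinitely many $C$. His coefficients are prime to $3r$, and must be divisible by a finite set of primes defined in terms of the newforms to be eliminated. Ours are explicit and may be divisible by $r$.

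We call an integer $C\ge1$ \emph{admissible} if each of its prime factors other than $r$ has even multiplicative order modulo $r$. Every quadratic non-residue modulo $r$ has even order.

\begin{theorem}\label{general}
Let $r\ge5$ be a prime and let $C$ be admissible. There is a constant $B(r,C)$ such that, for all primes $p>B(r,C)$, equation \eqref{rrpC} has no non-trivial primitive solution in any of the following cases:
\begin{enumerate}[\rm(a)]
\item $r^2\mid x+y$ and $r$ satisfies \textup{(R)};
\item $r\mid x+y$, the prime $r$ satisfies \textup{(Q)}, and no prime in $\{3,5,7,13\}\setminus\{r\}$ divides $C$;
\item $r\nmid x+y$, the order of $2$ modulo $r$ is even, and $C$ has an odd prime factor.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $r\ge5$ be a prime. For all sufficiently large primes $p$, equation \eqref{rrpC} has no non-trivial primitive solution at all in the following cases:
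\begin{enumerate}[\rm(i)]
\item $C=r$, and $r$ satisfies \textup{(R)} or \textup{(Q)};
\item $r$ satisfies \textup{(Q)}, and $C$ is admissible, has an odd prime factor, and is prime to $3\cdot5\cdot7\cdot13$;
\item $r$ satisfies \textup{(R)}, the order of $2$ modulo $r$ is even, and $C$ is admissible, has an odd prime factor, and has $v_r(C)\ne2$.
\end{enumerate}
\end{corollary}

For case (a) we carry over to signature $(r,r,p)$ the Eisenstein argument which Darmon gave for signature $(p,p,r)$ in \cite[Proposition~3.20 and Theorem~3.22]{darmon}. This needs the irreducibility of a mod $p$ representation. We prove it by the method of \cite[Theorem~2]{ppr}, which requires a prime of good reduction of bounded norm. Such a prime is supplied by a second Frey variety, an elliptic curve, in the spirit of the multi-Frey technique \cite{BMS}. Cases (b) and (c) use this elliptic curve alone. Its $2$-division field is the CM field $\Q(\zeta_r)$. We show that this property survives level lowering, and that it forces the Legendre parameter of the resulting curve to be a root of unity.

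\section{Two elimination criteria}

Throughout, $r\ge5$ is a prime, $\zeta$ is a primitive $r$-th root of unity, and
\[
L=\Q(\zeta),\qquad \omega=\zeta+\zeta^{-1},\qquad K=\Q(\omega),\qquad \eta=2-\omega.
\]
The element $\eta$ generates the unique prime $\fr$ of $K$ above $r$, which ramifies in $L$. A rational prime $q\ne r$ has even order modulo $r$ if and only if $-1$ is a power of $q$ modulo $r$, that is, if and only if the primes of $K$ above $q$ are inert in $L$.

For a prime $\fq$ of $K$ we write $N(\fq)$ for its norm and $I_\fq\subset D_\fq\subset G_K$ for inertia and decomposition groups. We denote by $\chi_\ell$ the $\ell$-adic cyclotomic character of $G_K$. Its reduction $\chibar_r$ for $\ell=r$ is the quadratic character of $L/K$.

By a \emph{newform} we mean a cuspidal Hilbert newform over $K$ of parallel weight $2$ and trivial character, with eigenvalues $a_\fq(f)\in\Qbar$. For a prime $\fP\mid\ell$ of $\Qbar$, the representation $\rho_{f,\fP}$ is irreducible, has determinant $\chi_\ell$, and satisfies local-global compatibility away from $\ell$; see \cite{carayol,taylor}. If $\fq\nmid\ell$ divides the level exactly once, then $a_\fq(f)=\pm1$ and
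\begin{equation}\label{steinberg}
\rho_{f,\fP}|_{D_\fq}\simeq\begin{pmatrix}\varepsilon\chi_\ell&*\\0&\varepsilon\end{pmatrix},
\qquad \varepsilon\text{ unramified},\quad \varepsilon(\Frob_\fq)=a_\fq(f).
\end{equation}
This remains true for $\ell=r$ and $\fq=\fr$ by \cite[Theorem~2]{wiles}. If $\fq$ does not divide the level, the Ramanujan bound \cite{blasius} gives
\begin{equation}\label{ramanujan}
a_\fq(f)\ne\pm(N(\fq)+1).
\end{equation}

The first criterion is a version of \cite[Proposition~3.20]{darmon} which allows further primes in the level. The method of proof is due to Ribet \cite{ribet}.

\begin{theorem}\label{eisenstein}
Let $r$ be regular. There is no newform $f$ such that
\begin{enumerate}[\rm(i)]
\item the level of $f$ is squarefree and divisible by $\fr$, and its other prime factors are inert in $L$;
\item $a_\fq(f)=1$ for every prime $\fq$ dividing the level;
\item $a_\fq(f)\in\calO_K$ and $a_\fq(f)\equiv1+N(\fq)\pmod\fr$ for all but finitely many $\fq$.
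\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $f$ exists and let $\rho=\rho_{f,\fP}$ with $\fP\mid r$. By (iii) and the Chebotarev density theorem, $\rhobar^{\rm ss}=1\oplus\chibar_r$. As $\rho$ is irreducible, \cite[Proposition~2.1]{ribet} provides a stable lattice $\Lambda$ whose reduction is a non-split extension
\[
0\longrightarrow 1\longrightarrow\overline\Lambda\longrightarrow\chibar_r\longrightarrow0.
\]
Since $[L:K]=2$ is prime to $r$, it is still non-split over $L$. Hence $\overline\Lambda$ cuts out a non-trivial abelian extension $M/L$ of exponent $r$, unramified outside the level of $f$.

Let $\fq$ divide the level. By (ii) and \eqref{steinberg}, the space of $\rho$ contains a line on which $D_\fq$ acts by $\chi_r$. Intersecting with $\Lambda$ and reducing, we get a line of $\overline\Lambda$ on which $D_\fq$ acts by $\chibar_r$. By (i) the prime $\fq$ does not split in $L$, so $\chibar_r|_{D_\fq}\ne1$. This line is therefore a complement to the trivial subrepresentation, and the extension splits on $D_\fq$. It follows that the prime of $L$ above $\fq$ splits completely in $M$. Thus $M/L$ is unramified everywhere, contradicting the regularity of $r$.
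\end{proof}

The second criterion concerns elliptic curves with a point of order $2$. For
\begin{equation}\label{model}
E\colon Y^2=X^3+aX^2+bX,\qquad d=a^2-4b,
\end{equation}
we have $\Delta=16b^2d$ and $c_4=16(b+d)$. The quotient of $E$ by $(0,0)$ is
\[
\widehat E\colon Y^2=X^3-2aX^2+dX,
\]
and passing to $\widehat E$ exchanges the square classes of $b$ and $d$. We recover these classes from point counts modulo $4$, as in \cite{katz}; see also \cite[\S2]{FK}.

\begin{lemma}\label{count}
Let $E$ be an elliptic curve \eqref{model} over a finite field $k$ of odd characteristic. Then $\#E(k)\equiv2\pmod4$ if and only if $b$ and $d$ are both non-squares.
\end{lemma}

\begin{proof}
The number $\#E(k)=\#\widehat E(k)$ is even. If $d$ or $b$ is a square, then $E$ or $\widehat E$ has full $2$-torsion, so it is divisible by $4$. Conversely, suppose that $4\mid\#E(k)$ and $d$ is not a square. Then $(0,0)=2P$ for some $P\in E(k)$, and the duplication formula gives $X(P)^2=b$.
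\end{proof}

\begin{theorem}\label{kronecker}
Suppose that $2$ has even order modulo $r$. Let $E/K$ be an elliptic curve such that
\begin{enumerate}[\rm(i)]
\item $E$ has good reduction at every prime of $K$ which splits in $L$;
\item with finitely many exceptions, $\#E(\F_\fq)$ is even for all $\fq$, and divisible by $4$ for all $\fq$ which split in $L$;
\item no curve $K$-isogenous to $E$ has all its $2$-torsion defined over $K$.
\end{enumerate}
Then $E$ has potentially good reduction everywhere.
\end{theorem}

\begin{proof}
By (ii) and Chebotarev, the image of $G_K$ acting on $E[2]$ has no element of order $3$. So $E$ has a $K$-rational point of order $2$, and hence a model \eqref{model}. By (iii), neither $b$ nor $d$ is a square in $K$.

By (ii), Lemma~\ref{count} and Chebotarev, every element of $G_L$ fixes $\sqrt b$ or $\sqrt d$. A group is not the union of two proper subgroups, so one of these square roots lies in $L$. The hypotheses and the conclusion are invariant under isogeny. Replacing $E$ by $\widehat E$ if necessary, we may therefore assume that $K(\sqrt d)=L$.

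The roots $e,\bar e$ of $X^2+aX+b$ are then complex conjugate elements of $L$. Put $\lambda=e/\bar e\neq1$, so that
\begin{equation}\label{jlambda}
j(E)=2^8\,\frac{(\lambda^2-\lambda+1)^3}{\lambda^2(1-\lambda)^2}.
\end{equation}
We claim that $\lambda$ is a unit. At a prime of $L$ fixed by complex conjugation, $e$ and $\bar e$ have the same valuation. Any other prime lies over a prime of $K$ which splits in $L$. It is odd, by our assumption on $2$, and $j(E)$ is integral there by (i). So \eqref{jlambda} shows that $\lambda$ has valuation zero there as well, proving the claim.

All complex absolute values of $\lambda$ equal $1$. By Kronecker's theorem $\lambda$ is a root of unity, so $\lambda=\pm\xi^2$ with $\xi^r=1$. If $\lambda=\xi^2$, then
\[
a^2/b=2+\lambda+\lambda^{-1}=(\xi+\xi^{-1})^2
\]
is a non-zero square in $K$. Then $b$ is a square, which is not the case. Hence $\lambda=-\xi^2$. Now $1-\lambda$ is either a unit or $2$, and $j(E)$ is an algebraic integer by \eqref{jlambda}.
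\end{proof}

\section{The Frey varieties}

In this section $x,y$ are coprime non-zero integers with $x+y\ne0$, and we put
\[
\delta=x^r+y^r,\qquad \varphi=x^2+\omega xy+y^2=(x+y)^2-\eta xy.
\]
We have $\delta=(x+y)N_{K/\Q}(\varphi)$. We will use the following classical facts.
\begin{itemize}
\item The number $x+y$ and the conjugates of $\varphi$ are pairwise coprime away from $\fr$.
\item A prime $q\not\equiv1\pmod r$ which divides $\delta$ divides $x+y$.
\item If $r\mid x+y$, then $v_r(\delta)=v_r(x+y)+1$.
\end{itemize}

\subsection{An elliptic curve}
Frey curves built from the factors of $\delta$ over $K$ were studied by Freitas in \cite{recipes}. We use the curve $E=E(x,y)$ over $K$ given by \eqref{model} with
\begin{equation}\label{freyE}
a=\eta(x-y),\qquad b=\eta\varphi,\qquad d=a^2-4b=(\zeta-\zeta^{-1})^2(x+y)^2.
\end{equation}

\begin{lemma}\label{lemE}
The curve $E$ is modular and has the following properties.
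\begin{enumerate}[\rm(i)]
\item Let $\fq\nmid2r$. If $\fq\nmid(x+y)\varphi$, then $E$ has good reduction at $\fq$. Otherwise it has multiplicative reduction, and $v_\fq(\Delta)=-v_\fq(j(E))=2v_\fq(\delta)$.
\item If $r\nmid x+y$, then $v_\fr(j(E))=0$ and $v_\fr(\Delta)=3$.
\item If $r\mid x+y$, then $v_\fr(j(E))=r-(r-1)v_r(\delta)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A prime $\fq\nmid2r$ divides at most one of $b$ and $d$. So if it divides $\Delta$ it does not divide $c_4$, and (i) follows.

In case (ii) we have $v_\fr(b)=v_\fr(d)=1$, and $b+d=a^2-3b$ also has valuation $1$. In case (iii) we have $v_\fr(b)=2$ and $v_\fr(d)=1+(r-1)v_r(x+y)>2$, so $v_\fr(b+d)=2$. Both assertions follow from $j(E)=2^8(b+d)^3/(b^2d)$.

Finally, by \cite[Theorem~6.3]{recipes}, an elliptic curve over a real abelian field unramified at $3$ is modular if it is semistable at the primes above $3$. This applies to $E$ by (i).
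\end{proof}

\subsection{An abelian variety}
The next construction is a form of Darmon's even Frey variety of signature $(r,r,p)$; see \cite[\S1.3]{darmon}. We need to know that its toric reduction is split, so we prove its local properties directly.

Put $\alpha=x^r$ and $\beta=-y^r$, so that $\alpha-\beta=\delta$. Let $\calX/\Q$ be the smooth projective curve
\[
\calX\colon\ Y^r=X^2\,\frac{X-\alpha}{X-\beta}.
\]
The map $X$ is totally ramified at four rational points $P_0,P_\alpha,P_\beta,P_\infty$ and unramified elsewhere, so $\calX$ has genus $r-1$. There are automorphisms
\[
[\zeta](X,Y)=(X,\zeta Y),\qquad \tau(X,Y)=\Bigl(\frac{\alpha\beta}{X},\,-\frac{x^3y}{Y}\Bigr),
\]
with $\tau^2=1$ and $\tau[\zeta]\tau=[\zeta]^{-1}$. The quotient by $[\zeta]$ has genus $0$, so $\Z[\zeta]$ acts on $\Jac(\calX)$. We define
\[
J=J(x,y)=(1+\tau)\Jac(\calX).
\]
The isogeny $[\zeta]-[\zeta]^{-1}$ exchanges $J$ and $(1-\tau)\Jac(\calX)$, so $\dim J=(r-1)/2$. The ring $\calO_K=\Z[\omega]$ acts on $J$ by endomorphisms defined over $K$, and they are fixed by the Rosati involution of the induced polarization. We thus obtain a compatible system of $2$-dimensional representations $\rho_{J,\mathfrak l}$ of $G_K$, indexed by the primes $\mathfrak l\mid\ell$ of $K$, with determinant $\chi_\ell$ and Frobenius traces $a_\fq(J)\in\calO_K$; see \cite{ribetRM}.

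\begin{proposition}\label{propJ}
Let $\fq$ be a prime of $K$ above the rational prime $q$.
\begin{enumerate}[\rm(i)]
\item We have $\rhobar_{J,\fr}^{\rm ss}=1\oplus\chibar_r$.
\item If $q\nmid r\delta$, then $J$ has good reduction at $\fq$.
\item Suppose that $q\mid\delta$, and that $r^3\mid\delta$ if $q=r$. Then $J$ has split toric reduction at $\fq$, and for every $\mathfrak l\mid\ell$ we have
\[
\rho_{J,\mathfrak l}|_{D_\fq}\simeq\begin{pmatrix}\chi_\ell&*\\0&1\end{pmatrix}.
\]
\item Suppose that $q\mid\delta$ and $q\ne r$, and let $p$ be an odd prime dividing $v_q(\delta)$. Then $J[p]$ is finite at $\fq$, that is, it extends to a finite flat group scheme over the integers of $K_\fq$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The class of $D=P_0+P_\infty-P_\alpha-P_\beta=(1+\tau)(P_0-P_\alpha)$ lies in $J(\Q)$. It is fixed by $[\zeta]$, hence killed by $\eta$. Suppose $D$ is the divisor of a function. This function is an eigenvector of $[\zeta]$, so it has the form $Y^ih(X)$. Its orders at $P_0$ and $P_\infty$ give $2i\equiv1\equiv-2i\pmod r$, which is absurd. So $J[\fr]$ has a non-zero rational point, and (i) follows from the value of the determinant.

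(ii) Consider the Gauss valuation of $\Q_q(X)$. If $q\nmid xy$, the points $0,\alpha,\beta,\infty$ are distinct modulo $q$, and the equation of $\calX$ reduces to that of a curve of genus $r-1$.

If $q\mid x$, we also use the Gauss valuation for $X'$, where $X=\alpha X'$ and $Y=x^3Y'$. The two reductions are
\[
Y^r=X^3/(X-\beta),\qquad Y'^r=-\beta^{-1}X'^2(X'-1).
\]
If $q\mid y$, we put $X=\beta X'$ and $Y=-yY'$, and the two reductions are
\[
Y^r=X(X-\alpha),\qquad Y'^r=-\alpha X'^2/(X'-1).
\]
As $r\ge5$, each of these four covers has exactly three branch points, hence genus $(r-1)/2$.

In all cases $\calX$ therefore has a regular model over $\Z_q$ whose special fibre has components with geometric genera adding up to $r-1$. Since $\calX$ has a rational point, the identity component of the special fibre of the N\'eron model of $\Jac(\calX)$ surjects onto the product of the Jacobians of the normalizations of these components \cite[\S9.2 and Theorem~9.5/4]{BLR}. Comparing dimensions, it is an abelian variety. So $\Jac(\calX)$ has good reduction, and so does $J$.

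(iii) Here $\alpha$ and $\beta$ are $q$-adic units. With $T=X-\beta$, the equation of $\calX$ reads
\[
Y^r=y^{2r}\,(1+T/\beta)^2\,(1-\delta/T).
\]
Put $R=1$ if $q\ne r$, and $R=|r|^{r/(r-1)}$ if $q=r$. The binomial series $(1+u)^{1/r}$ converges for $|u|<R$. Our hypothesis gives $|\delta|<R^2$, because $2r/(r-1)<3$. So the open annulus
\[
\calA\colon\ |\delta|/R<|T|<R
\]
is non-empty. In the Berkovich curve $\calX^{\rm an}$ over $\mathbb C_q$, its preimage is the disjoint union of the $r$ copies of $\calA$ given by
\[
\calA_\xi\colon\ Y=\xi\,y^2\,(1+T/\beta)^{2/r}(1-\delta/T)^{1/r},\qquad \xi\in\mu_r.
\]
The complement of $\calA$ consists of two closed discs. Each contains a point over which the cover is totally ramified, so each has connected preimage.

Contract these two preimages to points, and retract each $\calA_\xi$ to an interval. This maps $\calX^{\rm an}$ onto the graph $\Gamma$ with two vertices joined by $r$ edges, and the map is surjective on first homology. The group $H=H_1(\Gamma,\Z)$ has rank $r-1$, which is the genus of $\calX$. Hence $\calX$ is a Mumford curve over $\mathbb C_q$ and $H=H_1(\calX^{\rm an},\Z)$; see \cite[Chapter~4]{berkovich}. For every prime $\ell$, the uniformization of the Jacobian gives an exact sequence
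\begin{equation}\label{unif}
0\longrightarrow\Hom(H,\Q_\ell(1))\longrightarrow V_\ell(\Jac(\calX))\longrightarrow H\otimes\Q_\ell\longrightarrow0,
\end{equation}
compatible with $D_\fq$ and with the automorphisms of $\calX$.

We determine the actions on $\Gamma$. An element $\sigma\in D_\fq$ fixes both vertices. It sends $\calA_\xi$ to $\calA_{\sigma(\xi)}$, because the binomial series have coefficients in $\Q_q$. The involution $\tau$ sends $T$ to $\beta(\delta-T)/(\beta+T)$, so it preserves $|T|$ on $\calA$ and also fixes both vertices. Since $\tau[\zeta]\tau=[\zeta]^{-1}$, it acts on the edges by $\xi\mapsto c\,\xi^{-1}$ for some $c\in\mu_r$.

As $\sigma$ fixes $K$, it acts on $\mu_r$ either trivially or by inversion. In the second case, the fact that $\sigma$ commutes with $\tau$ gives $c^2=1$, hence $c=1$, and $\sigma$ acts on $\Gamma$ exactly as $\tau$ does. In both cases $\sigma$ acts trivially on the $\tau$-invariants of $H\otimes\Q$ and of its dual.

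Taking $\tau$-invariants in \eqref{unif} now gives the stated shape of $\rho_{J,\mathfrak l}|_{D_\fq}$. For $\ell\ne q$ it shows that inertia acts unipotently, so $J$ is semistable at $\fq$ by \cite[Proposition~3.5]{sga7}. The reduction is toric, and it is split because $D_\fq$ acts trivially on the character group.

(iv) We now have $R=1$, so the skeleton of each $\calA_\xi$ has length $v_q(\delta)$. At the two ends of $\calA$ the equation of $\calX$ reduces to $Y^r=X^2$ and to $Y^r=\beta^2(1-1/T')$, where $T=\delta T'$. Both curves are geometrically irreducible, so there is a single point of $\calX^{\rm an}$ above each end. Thus $\Gamma$, with all edges of length $v_q(\delta)$, is a skeleton of $\calX^{\rm an}$.

Over the unramified extension $F=K_\fq(\zeta)$ of $\Q_q$, the Jacobian has split toric reduction. The valuation of its period pairing $H\times H\to F^\times$ is the edge length pairing \cite[\S12]{sga7}, which is divisible by $p$. So the periods are units up to $p$-th powers, and $\Jac(\calX)[p]$ is finite over $F$, as for the Tate curve. Finiteness passes to the submodule $J[p]$ and descends along the unramified extension $F/K_\fq$.
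\end{proof}

\begin{corollary}\label{modJ}
Suppose that $r^3\mid\delta$. Then $J/K$ is semistable, and the system $(\rho_{J,\mathfrak l})$ arises from a newform whose level is the product of the primes of $K$ dividing $\delta$.
\end{corollary}

\begin{proof}
Semistability follows from Proposition~\ref{propJ}(ii) and (iii). Suppose $\rho_{J,\fr}$ is reducible over $\Qbar_r$. Its two diagonal characters are unramified outside $\fr$, by semistability, and one of them is trivial on $D_\fr$. That character has finite order, contradicting the absolute values of the Frobenius eigenvalues. So $\rho_{J,\fr}$ is absolutely irreducible.

We use the following case of a theorem of Skinner and Wiles \cite[Theorem~A]{SW}, as is done in \cite[\S2]{darmon}. Let $\rho$ be an irreducible, finitely ramified, $2$-dimensional $r$-adic representation of the absolute Galois group of a real abelian field, with $\det\rho=\chi_r$ and $\rhobar^{\rm ss}=1\oplus\chibar_r$. Suppose that at each place above $r$ the character $\chibar_r$ is non-trivial and $\rho$ has the shape $\left(\begin{smallmatrix}\chi_r&*\\0&1\end{smallmatrix}\right)$. Then $\rho$ is modular.

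Proposition~\ref{propJ} verifies these hypotheses for $\rho_{J,\fr}$. The level is given by local-global compatibility.
\end{proof}

The following is the semistable case of the irreducibility criterion of \cite[Theorem~2]{ppr}. We include the argument, since we have not determined the full endomorphism ring of $J$.

\begin{proposition}\label{irred}
Let $q_0\ne r$ be a prime. There is a constant $c(r,q_0)$ such that, if $r^3\mid\delta$ and $q_0\nmid\delta$, then $\rhobar_{J,\fp}$ is absolutely irreducible for all $\fp\mid p$ with $p>c(r,q_0)$.
\end{proposition}

\begin{proof}
Take $p>\max(r,q_0)$ and a prime $\fP\mid\fp$ of $\Qbar$. Suppose that $\rhobar_{J,\fp}$ is reducible over $\overline{\F}_p$, with diagonal characters $\psi_1,\psi_2$. They are unramified outside $p$, and $\psi_1\psi_2=\chibar_p$.

Let $v\mid p$ be a prime of $K$. By semistability, $J[p]$ has a filtration over $K_v$ whose graded pieces are finite. By \cite[Corollaire~3.4.4]{raynaud}, the restriction of $\psi_1$ to $I_v$ is a product of fundamental characters with exponents in $\{0,1\}$. As $\psi_1$ extends to $D_v$, these may be taken to be the fundamental characters of the residue field of $v$. As $v$ varies, reduction modulo $\fP$ indexes them by the elements $\sigma\in\Gal(K/\Q)$. Denote the exponents by $e_\sigma$. Class field theory gives
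\[
\prod_\sigma\sigma(u)^{e_\sigma}\equiv1\pmod{\fP}
\]
for every totally positive unit $u$ of $K$.

For each of the finitely many non-constant vectors $(e_\sigma)$, Dirichlet's unit theorem provides such a unit for which the product is different from $1$. So, for $p$ large in terms of $r$, the vector $(e_\sigma)$ is constant. Then one of $\psi_1,\psi_2$ is unramified at all finite places, and its order divides the narrow class number $h$ of $K$.

For $\fq_0\mid q_0$, it follows that $\fP$ divides the resultant of $X^h-1$ and $X^2-a_{\fq_0}(J)X+N(\fq_0)$. By the Weil bounds, this resultant is non-zero and lies in a finite set depending only on $r$ and $q_0$. This bounds $p$.
\end{proof}

\section{Application to $x^r+y^r=Cz^p$}

We need three further known results. The first is level lowering, due to Fujiwara \cite{fujiwara}, Jarvis \cite{jarvis1,jarvis2} and Rajaei \cite{rajaei}; the proof of \cite[Theorem~7]{FS} explains how their theorems combine. The other two are \cite[Theorems~6 and~8]{FS}.

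\begin{theorem}\label{tools}
The following statements hold.
\begin{enumerate}[\rm(i)]
\item Let $p\ge7$ be unramified in $K$ and let $\fP\mid p$. Let $g$ be a newform of level $\mathfrak m\mathfrak n$, where $\mathfrak m$ is squarefree and $\mathfrak n$ is prime to $p\mathfrak m$. Suppose that $\rhobar_{g,\fP}$ is irreducible and finite at every prime dividing $\mathfrak m$. Then $\rhobar_{g,\fP}\simeq\rhobar_{f,\fP}$ for a newform $f$ of level dividing $\mathfrak n$.
\item For $p$ large in terms of $K$, the representation $\rhobar_{E,p}$ is irreducible for every elliptic curve $E/K$ which is semistable at the primes above $p$.
\item Let $f$ be a newform with rational eigenvalues which is a twist of Steinberg at some prime. Then there is an elliptic curve over $K$ with the same $L$-function as $f$, whose conductor is the level of $f$.
\end{enumerate}
\end{theorem}

Fix $r$ and an admissible $C$, and suppose that Theorem~\ref{general} is false. Then there is an infinite set $\mathcal P$ of primes $p\nmid 30rC$, and for each $p\in\mathcal P$ a non-trivial primitive solution $(x,y,z)$ of \eqref{rrpC}, all in the same case (a), (b) or (c). We write $\delta=Cz^p$, $E$ and $J$ for the objects attached to the solution with exponent $p$, and we choose a prime $\fP\mid p$ of $\Qbar$. From now on, ``for large $p$'' means for all but finitely many $p\in\mathcal P$.

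We shall repeatedly use the following observation. If algebraic integers $u_p$ lie in a fixed finite set and $u_p\equiv0\pmod\fP$, then $u_p=0$ for large $p$.

\begin{lemma}\label{limit}
After replacing $\mathcal P$ by an infinite subset, there is a newform $f_0$, of level supported on the primes dividing $2rC$, such that $\rhobar_{E,p}\simeq\rhobar_{f_0,\fP}$ for all $p\in\mathcal P$. Moreover, if $q\nmid2rC$ is a fixed prime, then for large $p$ we have
\[
q\nmid\delta\qquad\text{and}\qquad a_\fq(E)=a_\fq(f_0)\quad\text{for all }\fq\mid q.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lemE}, the curve $E$ is modular. At each $\fq\nmid2rC$ it is semistable with $p\mid v_\fq(\Delta)$, so $\rhobar_{E,p}$ is finite at $\fq$. Its conductor exponents at the primes dividing $2rC$ are bounded in terms of $K$. By Theorem~\ref{tools}(ii), for large $p$ the representation $\rhobar_{E,p}$ is irreducible, hence absolutely irreducible since it is odd. By Theorem~\ref{tools}(i) it arises from one of finitely many newforms. One of them, $f_0$, occurs infinitely often.

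If $q\mid\delta$, then some $\fq\mid q$ divides $(x+y)\varphi$, and $E$ has multiplicative reduction at $\fq$. For $p\ne q$ this gives $a_\fq(f_0)\equiv\pm(N(\fq)+1)\pmod\fP$, which is impossible for large $p$ by \eqref{ramanujan}. Thus, for large $p$, we have $q\nmid\delta$ and $a_\fq(E)\equiv a_\fq(f_0)\pmod\fP$. The Hasse bound turns this congruence into an equality for large $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general} in case \textup{(a)}]
Since $r^2\mid x+y$, we have $r^3\mid\delta$. Fix a prime $q_0\nmid2rC$. By Lemma~\ref{limit}, $q_0\nmid\delta$ for large $p$. Hence, by Proposition~\ref{irred}, the representation $\rhobar_{J,\fp}$ is absolutely irreducible for large $p$, where $\fp=\fP\cap K$.

By Corollary~\ref{modJ} it is modular of squarefree level. By Proposition~\ref{propJ}(iv) it is finite at the primes which divide $\delta$ but not $rC$. We apply Theorem~\ref{tools}(i) and shrink $\mathcal P$ again. We obtain a newform $f$, of squarefree level dividing $rC$, such that
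\begin{equation}\label{congJ}
\rhobar_{J,\fp}\simeq\rhobar_{f,\fP}\qquad\text{for all }p\in\mathcal P.
\end{equation}
Let us check that $f$ has the three properties in Theorem~\ref{eisenstein}.

Let $\fq\mid rC$. By Proposition~\ref{propJ}(iii), any Frobenius element at $\fq$ has trace $N(\fq)+1$ on the left side of \eqref{congJ}. If $\fq$ did not divide the level of $f$, we would get $a_\fq(f)=N(\fq)+1$, against \eqref{ramanujan}. In particular $\fr$ divides the level. As $C$ is admissible, property (i) holds.

For $\fq$ dividing the level, \eqref{steinberg} now gives $a_\fq(f)(N(\fq)+1)\equiv N(\fq)+1\pmod\fP$. Taking $p$ large, we get property (ii).

Finally, fix $\fq\nmid2rC$. For large $p$, the variety $J$ has good reduction at $\fq$, by Lemma~\ref{limit} and Proposition~\ref{propJ}(ii). By the Weil bounds, $a_\fq(J)$ lies in a finite set independent of $p$. So \eqref{congJ} gives $a_\fq(f)=a_\fq(J)$ for large $p$. By Proposition~\ref{propJ}(i), this is an element of $\calO_K$ congruent to $1+N(\fq)$ modulo $\fr$, which is property (iii).

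Since $r$ is regular, this contradicts Theorem~\ref{eisenstein}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general} in cases \textup{(b)} and \textup{(c)}]
In case (b) let $\fq_1=\fr$. In case (c) we have $r\nmid C$, and we let $\fq_1$ be a prime of $K$ above an odd prime factor of $C$. By Lemma~\ref{lemE}, the integer $v_{\fq_1}(j(E))$ is negative. It is congruent modulo $p$ to $r-(r-1)v_r(C)$ in case (b), and to $-2v_{\fq_1}(C)$ in case (c). These are fixed non-zero integers. By the theory of the Tate curve, $p$ divides the order of $\rhobar_{E,p}(I_{\fq_1})$ for large $p$.

It follows that $f_0$ is a twist of Steinberg at $\fq_1$, since otherwise $\rho_{f_0,\fP}(I_{\fq_1})$ would be finite of order independent of $p$. By Lemma~\ref{limit} and strong multiplicity one, $f_0$ has rational eigenvalues. So Theorem~\ref{tools}(iii) attaches to $f_0$ an elliptic curve $E'/K$, which has good reduction outside $2rC$ and potentially multiplicative reduction at $\fq_1$. We obtain a contradiction by showing that $E'$ satisfies the hypotheses of Theorem~\ref{kronecker}.

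In both cases $2$ has even order modulo $r$. As $C$ is admissible, no prime of $K$ dividing $2rC$ splits in $L$. This gives hypothesis (i).

For each $\fq\nmid2rC$, Lemma~\ref{limit} gives
\begin{equation}\label{samecount}
\#E'(\F_\fq)=\#E(\F_\fq)\qquad\text{for large }p.
\end{equation}
By \eqref{freyE}, the curve $E$ has a $K$-rational point of order $2$, and $K(E[2])=L$. This gives hypothesis (ii).

We now prove hypothesis (iii) in case (c). Recall from \cite[\S5.6]{serre} that, for a curve with potentially good reduction at $\fr$, the image of $I_\fr$ on the $p$-torsion has order $12/\gcd(12,v_\fr(\Delta))$. For potentially multiplicative reduction the order divides $2p$. By Lemma~\ref{lemE}(ii), the group $\rhobar_{E,p}(I_\fr)$ has order $4$. Let $E''$ be $K$-isogenous to $E'$. Then $\rhobar_{E'',p}\simeq\rhobar_{E,p}$ for large $p$, so $E''$ has potentially good reduction at $\fr$ and its discriminant has odd valuation there. The discriminant is thus not a square, and $E''$ does not have full $2$-torsion over $K$.

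It remains to prove hypothesis (iii) in case (b). We first choose $q\in\{3,5,7,13\}$ with
\[
\Bigl(\frac rq\Bigr)=-1\qquad\text{and}\qquad q-1\mid r-1.
\]
If $r\equiv2\pmod3$ we take $q=3$. Otherwise $12\mid r-1$, and any prime provided by (Q) will do. We have $q\nmid2rC$, so $q\nmid\delta$ for large $p$.

As $q-1\mid r-1$, we have $\delta\equiv x+y\pmod q$. Therefore the coefficient $b=\eta\varphi$ of $E$ satisfies
\[
N_{K/\Q}(b)=r\,\frac{\delta}{x+y}\equiv r\pmod q,\qquad\text{and so}\qquad
\prod_{\fq\mid q}\Bigl(\frac b\fq\Bigr)=\Bigl(\frac rq\Bigr)=-1.
\]
Thus $b$ is a non-square modulo some $\fq\mid q$. Since $r\equiv1\pmod4$, quadratic reciprocity shows that $q$ is a non-residue modulo $r$. Hence $\fq$ is inert in $L=K(\sqrt d)$, and $d$ is also a non-square modulo $\fq$. By Lemma~\ref{count} and \eqref{samecount}, we get $\#E'(\F_\fq)\equiv2\pmod4$. This number is an isogeny invariant, and $2$-torsion injects under reduction at $\fq$. So hypothesis (iii) holds.

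By Theorem~\ref{kronecker}, the curve $E'$ has potentially good reduction at $\fq_1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $C=1$ and $p\ge3$. If $r\mid z$, then $r^3\mid x^r+y^r$, so $r^2\mid x+y$. We conclude by case (a) or case (b) of Theorem~\ref{general}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $p\ge3$. If $r\mid x+y$, then $v_r(x+y)=v_r(C)+p\,v_r(z)-1$, so $r^2\mid x+y$ unless $v_r(C)=2$. When $C=r$ we always have $r\mid x+y$, so (i) follows from cases (a) and (b) of Theorem~\ref{general}. Part (ii) follows from cases (b) and (c), and part (iii) from cases (a) and (c).
\end{proof}

\begin{thebibliography}{99}

\bibitem{berkovich}
V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem{ppr}
N.~Billerey, I.~Chen, L.~Dieulefait and N.~Freitas, A result on the equation $x^p+y^p=z^r$ using Frey abelian varieties, \emph{Proc. Amer. Math. Soc.} 145 (2017), 4111--4117.

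\bibitem{multifrey}
N.~Billerey, I.~Chen, L.~Dieulefait and N.~Freitas, A multi-Frey approach to Fermat equations of signature $(r,r,p)$, \emph{Trans. Amer. Math. Soc.} 371 (2019), 8651--8677.

\bibitem{programI}
N.~Billerey, I.~Chen, L.~Dieulefait and N.~Freitas, On Darmon's program for the generalized Fermat equation, I, arXiv:2205.15861.

\bibitem{legendre}
N.~Billerey, I.~Chen, L.~Dieulefait and N.~Freitas, Legendre descent for generalized Fermat equations, arXiv:2612.35775.

\bibitem{blasius}
D.~Blasius, Hilbert modular forms and the Ramanujan conjecture, in \emph{Noncommutative geometry and number theory}, Vieweg, 2006, 35--56.

\bibitem{BLR}
S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{BMS}
Y.~Bugeaud, M.~Mignotte and S.~Siksek, A multi-Frey approach to some multi-parameter families of Diophantine equations, \emph{Canad. J. Math.} 60 (2008), 491--519.

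\bibitem{carayol}
H.~Carayol, Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert, \emph{Ann. Sci. \'Ecole Norm. Sup.} 19 (1986), 409--468.

\bibitem{darmon}
H.~Darmon, Rigid local systems, Hilbert modular forms, and Fermat's last theorem, \emph{Duke Math. J.} 102 (2000), 413--449.

\bibitem{recipes}
N.~Freitas, Recipes to Fermat-type equations of the form $x^r+y^r=Cz^p$, \emph{Math. Z.} 279 (2015), 605--639.

\bibitem{freitas26}
N.~Freitas, On Fermat-type equations of signature $(r,r,p)$, arXiv:2609.32509.

\bibitem{FK}
N.~Freitas and A.~Kraus, Asymptotic Fermat over almost all real quadratic fields, arXiv:2612.28053.

\bibitem{FN}
N.~Freitas and F.~Najman, Two results on $x^r+y^r=dz^p$, \emph{Proc. Amer. Math. Soc.} 152 (2024).

\bibitem{FS}
N.~Freitas and S.~Siksek, The asymptotic Fermat's Last Theorem for five-sixths of real quadratic fields, \emph{Compos. Math.} 151 (2015), 1395--1415.

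\bibitem{fujiwara}
K.~Fujiwara, Level optimization in the totally real case, arXiv:math/0602586.

\bibitem{sga7}
A.~Grothendieck, Mod\`eles de N\'eron et monodromie, SGA~7, Expos\'e IX, Lecture Notes in Math. 288, Springer, 1972.

\bibitem{jarvis1}
F.~Jarvis, Mazur's principle for totally real fields of odd degree, \emph{Compositio Math.} 116 (1999), 39--79.

\bibitem{jarvis2}
F.~Jarvis, Correspondences on Shimura curves and Mazur's principle at $p$, \emph{Pacific J. Math.} 213 (2004), 267--280.

\bibitem{katz}
N.~M. Katz, Galois properties of torsion points on abelian varieties, \emph{Invent. Math.} 62 (1981), 481--502.

\bibitem{rajaei}
A.~Rajaei, On the levels of mod $\ell$ Hilbert modular forms, \emph{J. Reine Angew. Math.} 537 (2001), 33--65.

\bibitem{raynaud}
M.~Raynaud, Sch\'emas en groupes de type $(p,\dots,p)$, \emph{Bull. Soc. Math. France} 102 (1974), 241--280.

\bibitem{ribet}
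K.~A. Ribet, A modular construction of unramified $p$-extensions of $\Q(\mu_p)$, \emph{Invent. Math.} 34 (1976), 151--162.

\bibitem{ribetRM}
K.~A. Ribet, Galois action on division points of abelian varieties with real multiplications, \emph{Amer. J. Math.} 98 (1976), 751--804.

\bibitem{serre}
J.-P. Serre, Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques, \emph{Invent. Math.} 15 (1972), 259--331.

\bibitem{SW}
C.~M. Skinner and A.~J. Wiles, Residually reducible representations and modular forms, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 89 (1999), 5--126.

\bibitem{taylor}
R.~Taylor, On Galois representations associated to Hilbert modular forms, \emph{Invent. Math.} 98 (1989), 265--280.

\bibitem{wiles}
A.~Wiles, On ordinary $\lambda$-adic representations associated to modular forms, \emph{Invent. Math.} 94 (1988), 529--573.

\end{thebibliography}

\end{document}
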